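# Quasipolynomial positive laws for symmetric groups and lower bounds for separating words

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\mathrm{Sym}(k)$ satisfies a positive law of length $\exp(O(\log^7k\,\log\log k))$. The best previous bound was $\exp(O(k/\log k))$. This answers the question of Bulatov, Karpova, Shur and Startsev on the existence of short positive identities, and disproves a conjecture of Karpova and Shur. We deduce that the full transformation monoid on $k$ points has an identity of length $\exp(O(\sqrt{k\log k}))$. Hence separating two words of length $n$ can require $\Omega(\log^2 n/\log\log n)$ states for a deterministic automaton, and more than any power of $\log n$ for a permutation automaton.

## 1. Introduction

A word is *positive* if it contains no inverses. An *identity* of a monoid is a pair of distinct positive words in $x,y$ that agree under every substitution. For a group this is also called a *positive law*.

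Let $\mathrm{Sep}(n)$ be the least $k$ such that, for any two distinct binary words of length at most $n$, some deterministic automaton with $k$ states accepts exactly one of them. Define $\mathrm{Sepp}(n)$ likewise for automata whose letters permute the states. Two words cannot be separated with $k$ states exactly when they form an identity of the full transformation monoid $\mathcal T_k$, or of $\mathrm{Sym}(k)$ in the permutation case.

### Previous results

- Goralčík and Koubek [GK] posed the problem of estimating $\mathrm{Sep}(n)$ in 1986 and gave the lower bound $\Omega(\log n)$.
- Bulatov, Karpova, Shur and Startsev [BKSS] found positive laws for $\mathrm{Sym}(k)$ of length $e^{(2/3+o(1))k}$. They noted that the quasipolynomial laws of Kozma and Thom [KT] depend on inverses, and left the existence of short positive laws open.
- Xu and Regan [XR] obtained length $\exp(O(k/\log k))$, and $\mathrm{Sepp}(n)\ge(1-o(1))\log n\log\log n$.
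- Howe, Huffman, Kohlmeyer and Kruer [HHKK], as reported in [Bat], announced $\mathrm{Sep}(n)\ge(1-o(1))\log n\log\log n$.
- Karpova and Shur [KS, Conjecture 15] conjectured that the shortest positive laws for large $k$ belong to a class they call numerical. This would force length at least $\exp((1+o(1))\sqrt{k\log k})$ and give $\mathrm{Sepp}(n)=O(\log^2n/\log\log n)$; see [XR, §5].

The known upper bounds are powers of $n$. Robson [Ro] proved $\mathrm{Sepp}(n)=O(\sqrt n)$. Chase [Ch] proved $\mathrm{Sep}(n)\le n^{1/3+o(1)}$, and the preprint [Bat] lowers the exponent to $1/4$.

### New results

**Theorem A.** $\mathrm{Sym}(k)$ has a positive law $u=v$ with $|u|=|v|\le\exp(O(\log^7k\,\log\log k))$.

**Theorem B.** $\mathcal T_k$ has an identity $u=v$ with $|u|=|v|\le\exp(O(\sqrt{k\log k}))$.

Inverting these bounds gives the following.

**Corollary C.** There is $c>0$ such that, for all large $n$,
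$$\mathrm{Sepp}(n)\ge\exp\!\left(c\Big(\frac{\log n}{\log\log n}\Big)^{1/7}\right),\qquad \mathrm{Sep}(n)\ge c\,\frac{\log^2n}{\log\log n}.$$

By appending a common suffix, the two words can be taken to have length exactly $n$. Theorem A disproves the Karpova–Shur conjecture. The true orders of growth of $\mathrm{Sep}$ and $\mathrm{Sepp}$ remain open.

### Method

We follow the strategy of Bradford and Thom [BT], which builds on [KT]. They use random walks to produce many short pairs of words. For every generating pair of every group in a family, one of these pairs of words lands in a Borel subgroup. All Borel subgroups satisfy the same short law, and a balanced tree of commutators merges the candidates.

We replace pairs in a Borel subgroup by configurations called *frames*. Commutators are not available, so the main new step is a positive operation that merges two candidate frames (Proposition 10). It works because a frame lets positive words carry out any computation that uses little memory, including inversion.

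Sections 2–7 prove Theorem A. Section 8 deduces Theorem B by a separate random walk argument.

## 2. Conventions and tools

Throughout, $k$ is large and implied constants are absolute. A quantity is

- *small* if it is at most $\exp(O(\log^2k))$;
- *moderate* if it is at most $\exp(O(\log^4k\,\log\log k))$.

A probability is *noticeable* if its reciprocal is small.

We write $g(h)=ghg^{-1}$ and $[g,h]=ghg^{-1}h^{-1}$. "Simple" means finite, nonabelian and simple. The *diameter* of a finite group is the largest diameter of its connected undirected Cayley graphs.

We use the following published results, which rely on the classification of finite simple groups.

**(F1)** $\operatorname{diam}\mathrm{Alt}(n)\le\exp(O(\log^4n\,\log\log n))$ [HS].

**(F2)** A direct product of $m$ simple groups, each embeddable in $\mathrm{Sym}(k)$ and of diameter at most $d$, has diameter $O(m^3k^2d)$ [Do].

**(F3)** A primitive group of degree $n$ has a normal subgroup of index $\exp(O(\log^2n))$ that is trivial or is a direct power of a simple alternating group [Ma].

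**(F4)** A primitive group of degree $n$ has composition length $O(\log n)$ [GPRV].

**(F5)** Simple groups have even order and are 2-generated. There are at most two of any given order. Each of their elements is a commutator [LOST].

We also use two elementary facts. A subdirect product of simple groups is isomorphic to a direct product of some of them. A simple composition factor of a subgroup of $\mathrm{Sym}(n)$ embeds in $\mathrm{Sym}(n)$: follow a chain of point stabilisers until its image in that factor first becomes proper.

**Lemma 1 (mixing).** Let $\Gamma$ have diameter at most $D$. Let $Y_1,\dots,Y_t$ be generating lists, each containing $1$ and having at most $r$ entries. Choose $y_i$ uniformly and independently from $Y_i$. Then the distribution of $y_1\cdots y_t$ is within $\exp(-t/(2r^2D^2))$ of uniform in $\ell^2$.

*Proof.* Let $f\in\ell^2(\Gamma)$ be a unit vector of mean zero. Its translates average to zero, so one of them is at distance at least $1$ from $f$. Hence $\|yf-f\|\ge1/D$ for some $y\in Y_i$. The averaging operator $\mu_i$ of $Y_i$ therefore satisfies
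$$1-\|\mu_if\|^2=\frac1{2|Y_i|^2}\sum_{y,y'\in Y_i}\|yf-y'f\|^2\ge\frac1{r^2D^2}.$$
Multiply the resulting bounds on operator norms. ∎

**Lemma 2.** Let $L$ be the normal closure of $b$ in a finite group, and let $L_0$ be a proper subgroup of $L$. A uniformly random conjugate of $b$ lies outside $L_0$ with probability at least $1/\log_2|L|$.

*Proof.* Some set of at most $\log_2|L|$ conjugates of $b$ generates $L$. Every conjugate of this set has an element outside $L_0$. Average over these conjugates. ∎

## 3. The model groups

Let $T$ be a simple group that embeds in $\mathrm{Sym}(k)$. Call it *giant* if $T=\mathrm{Alt}(n)$ with $n\ge12$. Otherwise $|T|$ and $|\mathrm{Aut}\,T|\le|T|^2$ are small, by (F3) and (F5).

A *type* is a triple $\tau=(T,q,\theta)$ with $1\le q\le k$ and $\theta\in\mathrm{Aut}\,T$, where $T$ runs over representatives of the isomorphism classes. For giant $T$ we require $\theta$ to be conjugation by $(1\,2\cdots n)$ or by $(1\,2\cdots n-1)$. The number of types is small. Put
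$$N_\tau=T_1\times\dots\times T_q=T^q,\qquad G_\tau=N_\tau\rtimes\langle w_\tau\rangle .$$
Here $w_\tau$ has infinite order and permutes the factors cyclically, and $w_\tau^q$ acts on $T_1$ as $\theta$. We often omit the subscript $\tau$.

Elements of $Nw^j$ have *degree* $j$. An element of $G_\tau$ is determined by its degree and its action on $N$. The order of $w$ as an automorphism of $N$ is small. So is $|C_N(w)|=|C_T(\theta)|$.

Every group $T^q\rtimes\mathbb Z$, with $T$ and $q$ as above and $\mathbb Z$ transitive on the factors, has a degree-preserving isomorphism to some $G_\tau$. Indeed, multiplying $w$ by an element of $T_1$ changes $\theta$ by an arbitrary inner automorphism.

The *local subgroups* of a giant $T$ are the groups $\mathrm{Alt}(Y)$ with $|Y|=6$. For any other $T$, the only local subgroup is $T$ itself. Let $S(T)$ be the union of the local subgroups, and put
$$S_\tau=\bigcup_iS(T_i),\qquad S=\bigcup_\tau S_\tau\ \subseteq\ \mathbf N:=\prod_\tau N_\tau .$$
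The set $S$ is small and symmetric, and contains $1$. Each $S_\tau$ is invariant under $\mathrm{Aut}\,N_\tau$. For $s\in S$, write $s_\tau$ for its $\tau$-coordinate. Thus $s_\tau=s$ if $s\in S_\tau$, and $s_\tau=1$ otherwise. We let $w$ act coordinatewise on $\mathbf N$.

**Lemma 3.**

(a) Every element of $N_\tau$ is a product of $k^2$ elements of $S_\tau$.

(b) If $1\ne d\in T$, then some $\beta\in S(T)$ satisfies $1\ne[\beta,d]\in S(T)$.

(c) If $1\neq c\in S(T)$, then every element of $S(T)$, and hence of $T$, is a product of a small number of conjugates of $c$.

(d) Let $\varphi$ map $S$ to a group. Suppose that $\varphi(1)=1$, and that $\varphi(s)\varphi(t)=\varphi(s')\varphi(t')$ whenever $st=s't'$. Then $\varphi$ extends to a homomorphism on $\mathbf N$.

*Proof.* (a) In a giant factor, write each cycle as a product of transpositions, starting from its least point. Group these transpositions in consecutive pairs. The other case is immediate.

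(b) Take $\beta$ not commuting with $d$. In the giant case take it to be a 3-cycle.

(c) Given a local subgroup $H$, conjugate $c$ into $H$. Its class there generates $H$, so each element of $H$ is a product of at most $|H|$ conjugates of $c$.

(d) The map preserves inverses, and hence all relations of length at most four. So it is a homomorphism on each local subgroup, and images from different factors commute.

For a giant factor, use Carmichael's presentation on the generators $a_i=(1\,2\,i)$, with relations $a_i^3=(a_ia_j)^2=1$ for $i\ne j$. It gives a homomorphism agreeing with $\varphi$ on the $a_i$. The relations $a_ic=c'a_i$ extend this agreement to all 3-cycles, and the 3-cycles in a local subgroup generate it. ∎

## 4. Computing with positive words

Fix a type, a prime $e>k$, and a small number of variables $z_1,\dots,z_m\in Nw^e$. A *query* asks whether $z_a(s)=s'$, for specified $a$ and $s,s'\in S_\tau$.

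A function of these variables is *easy* if it is computed by a branching program of small size using these queries. Equivalently, it is computed by a deterministic procedure with $O(1)$ registers, each of small range, that may make queries and consult arbitrary fixed tables. Such procedures may call one another to bounded depth.

A function $F$ with values in a fixed coset $Nw^j$ is called easy if the conjugate $F(s)\in S_\tau$ is easy for every $s\in S_\tau$. Size bounds are always uniform over the indices involved. The following are easy.

1. Constants, inverses of easy elements, and products of a small number of easy elements. Follow $s$ through the successive conjugations, and search through $S_\tau$ to invert.
2. Any fixed power $z_a^R$, **with a size bound independent of $R$**. Find the period of $s$ under $z_a$, and look up $R$ modulo that period.
3. The components of an easy element of $N$, equality tests between easy elements, and each factor in the factorisation of Lemma 3(a).

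For the last item, a non-giant component is found by search. In a giant component, the image of a point is found by conjugating two 3-cycles whose supports meet only in that point. One can then traverse the cycles using $O(1)$ registers.

An *instruction* is a function that takes one of two fixed values in $N$, according to the answer to one query. The next lemma is Barrington's argument [Bar].

**Lemma 4.** An easy $N$-valued function is a product of a moderate number of instructions.

*Proof.* By item 3, it suffices to treat $c^f$, where $c\in N$ is constant and $f\in\{0,1\}$ is easy. Recursively halving paths in a branching program of size $B$ gives a formula for $f$ of depth $O(\log^2B)=O(\log^4k)$, built from queries by binary AND and NOT.

Write $c=[a,b]$, using (F5). Then $c^{f\wedge g}=[a^f,b^g]$ and $c^{\neg f}=c\,(c^{-1})^f$. By induction, a formula of depth $h$ needs at most $4^h$ instructions. ∎

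For a single variable $z\in Nw^e$, a *term* is a function $z\mapsto z^j(s)$ with $j\in\mathbb Z$ and $s\in S_\tau$.

**Lemma 5.** An instruction in $z$ is a product of a small number of terms.

*Proof.* We first interpolate, in the manner of Maurer and Rhodes [MR]. Given $s'\in S(T)$ and $t\in T$, we claim there is a word of small length, in one variable $\xi$ and constants from $T$, that equals $t$ at $s'$ and $1$ on the rest of $S(T)$.

Combine the words $\xi s^{-1}$, for $s\in S(T)\setminus\{s'\}$, in a balanced tree of commutators $[a,g(b)]$. By simplicity, the constants $g$ can be chosen to keep the value at $s'$ nontrivial. This word has length $O(|S(T)|^2)$ and vanishes on the rest of $S(T)$. Lemma 3(b) and (c) then change its value at $s'$ to $t$. This proves the claim.

By Lemma 3(a), it suffices to represent $c^f$, where $c\in S_\tau$ and $f$ is the answer to a query "$z(s)=s'$". The factor containing $z(s)$ depends only on $s$ and $e$. The claim gives a product of terms $b$ equal to $t_0^f$, for a fixed $t_0\ne1$ of $S_\tau$ in that factor.

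Since $\gcd(e,q)=1$, there is a fixed $i$ for which $z^i(b)$ lies in the factor containing $c$. It is again a product of terms, its value lies in $S_\tau$, and it is trivial exactly when $f=0$. Apply the claim to it with $s'=1$ and $t=c^{-1}$, and multiply by $c$. ∎

The next lemma removes the inverses. The point is that $z$ has few possible behaviours on one local subgroup.

**Lemma 6.** There is a moderate $R_1$ with the following property. For every term $z^j(s)$, there are $s_0,\dots,s_{R_1-1}\in S_\tau$ such that, for all $z$,
$$z^j(s)=s_0\;z(s_1)\;z^2(s_2)\cdots z^{R_1-1}(s_{R_1-1}).$$

*Proof.* Let $H$ be a local subgroup containing $s$, and put $L_z=\langle z^i(H):i\in\mathbb Z\rangle$. Attach the following data to $z$.

- If $T$ is not giant, record the automorphism of $H$ induced by $z^q$.
- If $H=\mathrm{Alt}(Y)$, view $z$ as a permutation of $nq$ points. Record its first-return map on $Y$ and the six return times.

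In each case the data determine all relations among the elements $z^i(h)$, for $h\in H$. The number of possible data is small. It therefore suffices to prove the formula for $z$ in a small set $\mathcal Z$ of representatives.

Let $\Gamma\le\prod_{z\in\mathcal Z}L_z$ be generated by the subgroups
$$H_i=\{(z^i(h))_{z\in\mathcal Z}:h\in H\}\qquad(i\in\mathbb Z).$$
In the non-giant case $L_z=N$. In the giant case, $L_z$ is the product of the alternating groups on the connected components of the set system $\{z^iY\}$. Thus $\Gamma$ is a subdirect product of a small number of simple groups embeddable in $\mathrm{Sym}(k)$. So $\log|\Gamma|$ is small, and $\operatorname{diam}\Gamma$ is moderate by (F1) and (F2).

An automorphism of $\Gamma$ of finite order sends each $H_i$ to $H_{i+1}$. Hence the chain $\langle H_0,\dots,H_i\rangle$ increases strictly until it reaches $\Gamma$. It follows that any $\lceil\log_2|\Gamma|\rceil$ consecutive $H_i$ generate $\Gamma$.

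Apply Lemma 1 to the unions of successive blocks of this many subgroups. It gives $\Gamma=H_0H_1\cdots H_{R_1-1}$ for a moderate $R_1$. Finally, $(z^j(s))_{z\in\mathcal Z}$ belongs to $\Gamma$. ∎

**Proposition 7.** For each type $\tau$, let $F_\tau$ be an easy $N_\tau$-valued function of $z_1,\dots,z_m\in N_\tau w^e$. There is a moderate $R_0$, depending only on $k$ and the size bounds, with the following property. For every $R\ge R_0$ there are $s_1,\dots,s_R\in S$ and indices $a_1,\dots,a_R$ such that
$$\prod_{i=1}^R\big((s_i)_\tau\,z_{a_i}\big)=F_\tau(z_1,\dots,z_m)\,w^{eR}$$
for all types $\tau$ and all values of the variables.

*Proof.* First let $m=1$. The $N_\tau$-valued function $\Phi_\tau(z)=F_\tau(z)w^{eR}z^{-R}$ is easy, with a bound independent of $R$. By Lemmas 4 and 5 it is a product of a moderate number of terms.

List the terms for all types consecutively, and give each term a block of $R_1$ positions. If the block for $z^j(s)$ follows $p$ earlier positions, fill it by applying Lemma 6 to $z^{j-p}(s)$. Fill the unused positions with $1$. A block belonging to one type has trivial entries in every other type. Hence
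$$\prod_{i=1}^R\big((s_i)_\tau z\big)=\Big(\prod_{i=1}^Rz^{i-1}\big((s_i)_\tau\big)\Big)z^R=\Phi_\tau(z)z^R=F_\tau(z)w^{eR}.$$

For general $m$, write each $F_\tau$ as a product of instructions, and list the instructions for all types consecutively. Regard an instruction for one type as the constant $1$ in the other types. Each instruction involves only one variable, so the first case realises it in a block of any sufficiently large length. For a block following $p$ earlier positions, first conjugate the instruction by $w^{-ep}$. Let the last block absorb the excess length. ∎

We shall need one particular easy computation.

**Lemma 8.** There is a small $M$, depending only on $k$, with the following property. Let $T$ be a factor of $N$, and let $d_1,\dots,d_l,t$ be easy $T$-valued functions, with $l$ small. Then there are easy $T$-valued functions $\gamma_i$ such that
$$\gamma_1(d_1)\cdots\gamma_l(d_l)=t$$
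whenever at least $M$ of the $d_i$ are nontrivial.

*Proof.* By item 3 and a table for Lemma 3(c), there is a small $M_0$ such that, given $1\ne c\in S(T)$, we can easily write any easy element of $T$ as a product of $M_0$ factors, each a conjugate of $c$ or $1$. Put $M=M_0|S(T)|^2$.

For each nontrivial $d_i$, find the first $\beta_i$ satisfying Lemma 3(b). Some value $c=[\beta_i,d_i]$ occurs at least $M_0|S(T)|$ times. Take the first such $c$, and call the indices where it occurs *active*.

From a fixed table choose $\rho_i\in T$ so that, along the active indices, $\rho_i(c)$ runs cyclically through the conjugacy class of $c$. It makes at least $M_0$ full passes. At inactive indices put $\rho_i=\beta_i=1$. Define
$$h_0=1,\qquad h_i=\rho_i(d_i)\cdots\rho_1(d_1).$$
By selecting at most one index in each pass, choose $\varepsilon_i\in\{0,1\}$, zero at inactive indices, with
$$\prod_i\rho_i(c)^{\varepsilon_i}=t\,h_l^{-1}.$$
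Set $\gamma_i=h_{i-1}^{-1}\rho_i\beta_i^{\varepsilon_i}$. Then $\gamma_i(d_i)=h_{i-1}^{-1}\,\rho_i(c)^{\varepsilon_i}\,h_i$, and the product telescopes to $t$.

The construction uses only counting, search, tables and items 1–3, nested to bounded depth. So the $\gamma_i$ are easy. ∎

## 5. Merging frames

Fix letters $x_1,\dots,x_r$ with $2\le r\le k^8$. A *point* $p$ of type $\tau$ assigns to these letters elements of $N_\tau w_\tau$ such that the ratios $x_ix_1^{-1}$ generate $N_\tau$. Put $|p|=|N_\tau|$. There are at most $\exp(k^{O(1)})$ points.

Two points are *isomorphic* if a degree-preserving isomorphism of their groups carries one to the other. When a point is fixed, we write words for their values.

A *family* $A=(A_s)_{s\in S}$ consists of positive words of a common length $|A|\ge1$. It is a **frame at $p$** if, at some point isomorphic to $p$, say of type $\tau$,
$$A_s=s_\tau A_1\qquad\text{for all }s\in S.\tag{1}$$
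Adding a common suffix preserves this property. So does adding a common prefix, as one sees by conjugating the point.

Where (1) holds, we can apply Proposition 7 to variables of the form $z=A_1Y$, with $Y$ a positive word. Indeed, $s_\tau z$ is then the value of the positive word $A_sY$.

Call a prime *admissible* if it exceeds $k$ and exceeds $|\mathrm{Aut}\,T|$ for every non-giant $T$. This threshold is small. An admissible prime divides no $|\mathrm{Aut}\,N_\tau|$.

**Lemma 9.** For every family $A$ there are distinct positive words $E_1,\dots,E_r$, of a common length at most a moderate multiple of $|A|$, such that at every point $p$:

(a) if $A$ is a frame, then all the $E_i$ have the same value;

(b) if all the $A_s$ have the same value, then the $E_i$ do not all have the same value.

*Proof.* Choose the least admissible primes $e>|A|$ and $R\ge R_0$. Take $s_1,\dots,s_R$ from Proposition 7 with $m=1$ and all $F_\tau=1$. Put
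$$E_i=\prod_{j=1}^R\big(A_{s_j}\,x_i\,x_1^{e-|A|-1}\big).$$
Where (1) holds, every $E_i$ equals $w^{eR}$. This proves (a).

In case (b), $E_i=(A_1x_ix_1^{e-|A|-1})^R$. The $R$th power map on $\mathrm{Aut}\,N$ is injective. So equality of all the $E_i$ would force equality of all the $x_i$, whose ratios generate $N$. ∎

**Proposition 10 (merging).** Given families $A,B$ and a number $\nu$, there is a family $C$, of length at most a moderate multiple of $\max(|A|,|B|)$, that is a frame at $p$ whenever

(i) $A$ is a frame at $p$ and $|p|\ge\nu$; or

(ii) $B$ is a frame at $p$ and $|p|\le\nu$.

*Proof.* We first build equations that test $A$. When a test fails, we use $B$ to turn the discrepancy into a correction.

**Step 1: the tests.** Pad $A$ to an admissible prime length. Apply Proposition 7 to the constant functions $s_\tau$, with the number of factors also an admissible prime. This gives a family $A'$ whose length $D$ is a product of two admissible primes, and such that (1) implies $A'_s=s_\tau w^D$.

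Let $E_i$ be the words of Lemma 9 for $A'$. The *tests* are the following equations.

- **(T1)** $A'_sA'_t=A'_{s'}A'_{t'}$, whenever $s\,w^D(t)=s'\,w^D(t')$ in $\mathbf N$.
- **(T2)** $A'_s=A'_1$, whenever $s\in S_\sigma$ and $|N_\sigma|<\nu$.
- **(T3)** $E_i=E_1$, for all $i$.

The number of tests is small, and the two sides of each have equal length. In case (i), all the tests hold and $A'$ is a frame.

**Step 2: if $|p|\le\nu$ and all tests hold at $p$, then $A'$ is a frame at $p$.**

Let $p$ have type $\tau$. Put $a=A'_1$ and $\varphi(s)=A'_sa^{-1}\in N_\tau$. Test (T1) for the pairs $(1,t)$ and $(w^D(t),1)$ gives
$$a(\varphi(t))=\varphi(w^D(t)).\tag{2}$$
Given (2), the tests (T1) are the hypothesis of Lemma 3(d). So $\varphi$ extends to a homomorphism $\mathbf N\to N_\tau$ satisfying (2).

By (T3) and Lemma 9(b), $\varphi$ is nontrivial on some $N_\sigma$. Its kernel there is $w_\sigma^D$-invariant, and $w_\sigma^D$ is transitive on the factors. Hence $\varphi$ is injective on $N_\sigma$.

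By (T2), $|N_\sigma|\ge\nu\ge|N_\tau|$. Thus $\varphi$ restricts to an isomorphism $N_\sigma\to N_\tau$. It is trivial on all the other types, since $N_\tau$ has trivial centre.

By (2), the automorphisms $\varphi w_\sigma\varphi^{-1}$ and $w_\tau$ have the same $D$th power in $\mathrm{Out}\,N_\tau$. Since $D$ is coprime to the order of that group, they are equal there. So the isomorphism $N_\sigma\to N_\tau$ extends to a degree-preserving isomorphism $G_\sigma\to G_\tau$. Pulling $p$ back along it gives (1) for $A'$.

**Step 3: the form of $C$.** Let $Y$ range over the words $A'_s$ and the sides of the tests. Choose the least admissible prime $e$ exceeding all the lengths $|B_1Y|$. Replace each $Y$ by $B_1Yx_1^{e-|B_1Y|}$.

Denote the resulting family by $A''$ and the resulting tests by $U_j=V_j$. The new tests are equivalent to the old ones, and $A''$ is a frame wherever $A'$ is. The words $A''_s,U_j,V_j$ can all serve as variables in Proposition 7, using $B$.

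Take a sequence of slots $i=1,\dots,l$, each with a label $(s(i),j(i))$. Every label $(s,j)$ with $s\ne1$ occupies $kM$ consecutive slots, where $M$ comes from Lemma 8. Thus $l$ is small. Define
$$C_s=A''_s\prod_{i=1}^lP_iW_{i,s},\qquad
W_{i,s}=\begin{cases}U_{j(i)}&\text{if }s=s(i),\\ V_{j(i)}&\text{otherwise.}\end{cases}$$
The $P_i$ are positive words of length $eR$, to be chosen in Step 4. Here $R$ is moderate and sufficiently large, and $R+1$ is an admissible prime. The family $C$ has the required length.

If all the tests hold at $p$, the product following $A''_s$ has a value independent of $s$. By Steps 1 and 2, $C$ is then a frame in both cases (i) and (ii), whatever the $P_i$ are.

**Step 4: choosing the $P_i$.** It remains to treat a point at which $B_s=s_\tau B_1$ for all $s$, and some $\delta_j=U_jV_j^{-1}$ is nontrivial. Put
$$g_i=P_1V_{j(1)}\cdots P_{i-1}V_{j(i-1)}P_i .$$
Its degree is $D_i=ie(R+1)-e$. Write $g_i=\gamma_iw^{D_i}$ and $d_i=w^{D_i}(\delta_{j(i)})$. Direct multiplication gives
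$$C_sC_1^{-1}=A''_s\Big(\prod_{i:\,s(i)=s}\gamma_i(d_i)\Big)(A''_1)^{-1}.$$
So it suffices to arrange, for every $s\neq 1$, that
$$\prod_{i:\,s(i)=s}\gamma_i(d_i)=(A''_s)^{-1}s_\tau A''_1.\tag{3}$$

The $d_i$ and the right side of (3) are easy $N$-valued functions of our variables. Suppose $\delta_j\ne1$. Since $e(R+1)$ is coprime to $q$, the degrees $D_i$ of the slots labelled $(s,j)$ take every residue modulo $q$ at least $M$ times. So in every factor of $N$, at least $M$ of the $d_i$ in (3) have a nontrivial component.

Lemma 8, applied in each factor, gives easy functions $\gamma_i$ solving (3). To produce them, the $P_i$ must take the values
$$P_1=g_1,\qquad P_i=V_{j(i-1)}^{-1}\,g_{i-1}^{-1}\,g_i\quad(i>1),\qquad\text{where }g_i=\gamma_iw^{D_i}.$$
These are easy functions of degree $eR$. They depend on $R$ only through constants, so their size bounds are independent of $R$. Proposition 7 realises them by positive words of length $eR$, for all types at once. ∎

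## 6. Random walks find frames

**Proposition 11.** For each type $\tau$ there is a random family of moderate length that is a frame at any given point of type $\tau$ with noticeable probability.

*Proof.* Put $y_i=x_ix_1^{-1}$. A product of $\ell$ uniformly random letters has the form
$$y_{i_1}\;x_1(y_{i_2})\cdots x_1^{\ell-1}(y_{i_\ell})\cdot x_1^\ell .$$
By Lemma 1, (F1) and (F2), for a sufficiently large moderate $\ell$ it is within $e^{-k}$ of uniform on $Nw^\ell$ in total variation. Multiplying by $x_1^{-\ell}$ gives a group word that is equally close to uniform on $N$.

We use only a small number of independent samples. Their total error is negligible compared with a noticeable probability, so we treat them as uniform. Each of the first four steps below succeeds with noticeable conditional probability.

**Step 1: a word acting as $w$.** Let $o$ be the order of $w$ on $N$. Let $W$ be $x_1\cdots x_r$ followed by a random positive word as above, with $|W|\equiv1\pmod o$. With probability $1/|C_N(w)|$, the automorphism induced by $W$ is conjugate to $w$ under $N$. After conjugating the point, we may assume that $W$ acts as $w$.

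**Step 2: prescribed first components.** There are $m\le k$ and nontrivial $c_1,c_2\in T$ such that:

- the elements $\theta^i(c_j)$ generate $T$;
- for uniform $g\in T$, the power $g^m$ equals each of $1,c_1,c_2$ with noticeable probability.

For non-giant $T$, take $m=1$ and a generating pair. For giant $T$, take $c_1=c_2=(1\,2\,n)$ and an integer $m\in[n-6,n-3]$ coprime to $6$. The $m$-cycles have density $\Omega(1/n)$, as do the disjoint products of an $m$-cycle and a 3-cycle. The $m$th powers of the latter are equidistributed among the 3-cycles.

Let $K_1,K_2$ be $m$th powers of independent random elements of $N$. Assume that their first components are $c_1,c_2$. The conjugates $W^{qi}(K_j)$, for $0\le i<o$, then have first components $\theta^i(c_j)$. So for every $t\in T$, a fixed word of moderate length in these conjugates has first component $t$.

**Step 3: isolating the first factor.** Define random words
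$$Y_0=g^m,\qquad Y_{j+1}=[Y_j,\,g(Y'_j)],$$
where each $g$ is a fresh random element of $N$, and $Y'_j$ is an independent copy of $Y_j$. The components of $Y_j$ are independent and identically distributed. Let $\alpha_j$ be the probability that a given component is nontrivial. Both $\alpha_0$ and $1-\alpha_0$ are noticeable. Lemma 2, applied to a centraliser, gives
$$\alpha_j^2/k^2\le\alpha_{j+1}\le\alpha_j^2 .$$
Take the first $j$ with $\alpha_j\le1/(2k)$. Then $2^j$ is small and $\alpha_j$ is noticeable. So $Y=Y_j$ has moderate length. It lies in $T_1\setminus\{1\}$ with probability $\alpha_j(1-\alpha_j)^{q-1}\ge\alpha_j/2$.

**Step 4: obtaining all of $S_\tau$.** Guess $\beta,c\in S(T_1)\setminus\{1\}$ uniformly. By Lemma 3(b), $[\beta,Y]=c$ with noticeable probability.

By Lemma 3(c), each element of $S(T_1)$ is a product of a small number of conjugates of $c$. Substitute $[\beta,Y]$ for $c$, and represent $\beta$ and the conjugators by the words of Step 2. The other components of those words have no effect, because $Y\in T_1$.

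Conjugating by powers of $W$, we obtain for every $s\in S$ a group word of moderate length with value $s_\tau$. For $s\notin S_\tau$ we use the empty word.

**Step 5: making the words positive.** The value of $W^o$ is the central element $w^{o|W|}$. Every letter $x_i$ begins some cyclic shift of $W^o$. So the rest of that shift is a positive word with value $x_i^{-1}W^o$.

Substitute these words for the inverse letters. Each word from Step 4 becomes a positive word with value $s_\tau W^{oh}$ and length $o|W|h$, for some $h$. Pad with copies of $W^o$ to a common positive length. The resulting family satisfies (1). ∎

**Theorem 12.** There are two distinct positive words in $x_1,\dots,x_r$, of equal length at most $\exp(O(\log^6k\,\log\log k))$, that agree at every point.

*Proof.* For each type, take a sufficiently large small number of independent samples from Proposition 11. By a union bound over the $\exp(k^{O(1)})$ points, we can fix the samples so that every point has a frame among the families sampled for its type.

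Place all the samples at the leaves of a balanced binary tree, in decreasing order of $|N_\tau|$. At each internal node apply Proposition 10, with $\nu$ weakly between the orders occurring on the left and those occurring on the right. If a leaf sampled for the type of $p$ is a frame at $p$, then so is each of its ancestors. Hence the root is a frame at every point.

The tree has depth $O(\log^2k)$, and each level multiplies the length by a moderate factor. Apply Lemma 9 to the root and take $E_1,E_2$. ∎

## 7. Proof of Theorem A

**Lemma 13.** A transitive group $G$ of degree at most $k$ has moderate diameter. It has a series $G=G_0\ge\dots\ge G_h=1$ of normal subgroups, with $h=O(\log k)$, in which each layer $G_j/G_{j+1}$ is of one of two kinds.

(a) It is a product of at most $k$ copies of a simple group embeddable in $\mathrm{Sym}(k)$.

(b) It embeds in a product of abelian groups in such a way that, for all $v\in G$ and $\delta\in G_j$, every coordinate of the sequence $(v^i(\delta))_{i\ge0}$ has small period.

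*Proof.* Take a maximal chain of block systems, from the whole set down to the singletons. For a block $B$ at level $i$, its stabiliser induces a primitive group $P_B$, of degree $n_i$, on the next-level blocks inside $B$. We have $\prod n_i\le k$.

Choose a chief series of one such $P_B$ through the subgroup in (F3), and transport it by $G$ to the other blocks at that level. Filter the kernel of the action on level $i$ by requiring the induced element of every $P_B$ to lie in successive terms of its series. This gives normal subgroups of $G$. By (F4), there are $O(\sum\log n_i)=O(\log k)$ layers in total.

Each layer embeds in a product of isomorphic chief factors. By normality, each projection is trivial or onto. If the chief factor is nonabelian, this gives (a). There are at most $k$ simple factors because each has even order and $2^k\nmid k!$.

If the chief factor is abelian, $P_B$ acts on it through a group of small order, by (F3). Some power $v^a$ with $1\le a\le k$ stabilises $B$. Hence a small power of $v$ stabilises $B$ and acts trivially on this coordinate. This gives (b).

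An abelian layer has exponent at most $k$ and order at most $k!$, so its diameter is at most $k^3$. By (F1)–(F3), a nonabelian layer at level $i$ has diameter at most $k^{O(1)}\operatorname{diam}T$, where $T$ is its simple factor. At each level, (F3) bounds the product of the orders of these groups $T$ by $\exp(O(\log^2n_i))$, apart from the layers inside the alternating power. That subgroup lies in the socle of $P_B$, so it contributes at most two layers, and (F1) applies to each.

Schreier's lemma shows that $2\operatorname{diam}+1$ is submultiplicative in extensions. Therefore
$$\operatorname{diam}G\le k^{O(\log k)}\exp\Big(O\Big(\sum_i\log^4n_i\,\log\log k\Big)\Big),$$
which is moderate. ∎

By restricting to orbits, it suffices to find words that agree on every pair $x,y$ generating a transitive group $G$ of degree at most $k$. We give two operations on a pair of distinct positive words $u,v$ of equal length. Neither operation depends on $G$. Write $\delta=uv^{-1}$.

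**The abelian operation.** Let $Q$ be a small bound for the periods in Lemma 13(b). Choose a small $l$ with $2^l>(l+1)^{Q^2}$. By pigeonhole, two distinct strings in $\{0,1\}^l$ have the same number of ones in every residue class of positions, for every modulus at most $Q$.

In both strings substitute $u$ for $1$ and $v$ for $0$. A string $\varepsilon$ then has value
$$\Big(\prod_{i=0}^{l-1}v^i(\delta)^{\varepsilon_i}\Big)v^l .$$
If $\delta\in G_j$ and that layer is of kind (b), the two new words therefore agree modulo $G_{j+1}$.

**The nonabelian operation.** Put $l=k^7$. Let $p_1,\dots,p_l$ be independent random words, each a product of a moderate number of uniform choices from $(1,x,y)$. By Lemmas 1 and 13, we can arrange that each $p_i$ takes every value in $G$ with probability at least $1/(2|G|)$.

Let $X_0=p_1v\,p_2v\cdots p_lv$, and let $X_i$ be the same word with its $i$th displayed $v$ replaced by $u$. These are distinct words of equal length, and
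$$X_iX_0^{-1}=g_i(\delta),\qquad g_i=p_1v\cdots p_{i-1}v\,p_i .$$

Let $L$ be the normal closure of $\delta$ in $G$. Until the ratios generate $L$, Lemma 2 shows that each new ratio enlarges the subgroup they generate with conditional probability at least $1/(2k^2)$. At most $k^2$ enlargements are needed. Splitting the indices into $k^2$ blocks of length $k^5$, we see that the ratios fail to generate $L$ with probability at most $k^2e^{-k^3/2}$. There are at most $k\cdot k!^2$ pairs $x,y$. So we can fix the $p_i$ such that the ratios generate $L$ for every pair.

The operation substitutes $X_0,\dots,X_l$ into the two words of Theorem 12, with $r=l+1$.

Suppose that $\delta\in G_j$ and that layer is of kind (a). The image $\bar L$ of $L$ modulo $G_{j+1}$ is a product of some of the simple factors of the layer. Lift the $X_i$ to the degree-one elements $(X_iX_0^{-1})\xi$ of $\bar L\rtimes\langle\xi\rangle$, where $\xi$ has infinite order and acts as $X_0$.

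Projecting to any $\xi$-orbit of simple factors gives, up to isomorphism, a point in the sense of Section 5. The new words agree in all these projections and have equal degree. Hence they agree modulo $G_{j+1}$.

**Conclusion.** Both operations produce distinct positive words of equal length. Both preserve equality of the two words in any quotient of $G$. Applying one and then the other therefore turns agreement modulo $G_j$ into agreement modulo $G_{j+1}$.

Start from $(u,v)=(x,y)$ and perform $O(\log k)$ such rounds. Each round multiplies the length by at most $\exp(O(\log^6k\,\log\log k))$. This proves Theorem A. ∎

## 8. Proof of Theorem B

In this section maps act on the right, and the *rank* of a map is the size of its image. We reduce to permutations by finding a word of minimum rank. Stationary weights, chains of subspaces and prime cycles are familiar tools in the theory of synchronising automata; see [St, BS].

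**Lemma 14.** Let $|E|\le k$ and $t\ge1$. Let $b:E\to E$ be any map. Let $c$ be a permutation of $E$ with at most $t$ nontrivial cycles, all of prime length. A *random step* is $bc^a$, with $a$ uniform modulo the order of $c$. Let $\Sigma$ be the semigroup generated by the steps. Then a product of $k^{3t+6}$ independent steps has minimum rank in $\Sigma$ with probability at least $1/2$.

*Proof.* The steps define a Markov chain on $E$.

**Reaching the recurrent states.** After its initial state, a shortest path to the recurrent states enters each $c$-orbit at most once. So it has length at most $k$ and probability at least $k^{-t}$. Hence the first $k^{t+2}$ steps map all of $E$ into the recurrent states, except with probability at most $ke^{-k}$.

Every element of $\Sigma$ preserves each recurrent class. It therefore suffices that the following steps attain the minimum possible rank on each recurrent class $K$. Fix such a class. It is a union of $c$-orbits.

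**An integral stationary measure.** Form a directed multigraph on the $c$-orbits in $K$. For each $p\in K$, draw an edge from the orbit of $p$ to the orbit of $pb$. Let $\pi(p)$ be the number of spanning trees directed towards the orbit of $p$.

By the Markov chain tree theorem, $\pi$ is a stationary measure on $K$. It is $c$-invariant. Its values are positive integers bounded by the product of the outdegrees, which is at most $k^t$.

For $Y\subseteq K$, write $Yg^{-1}$ for its preimage in $K$. Call $Y$ *settled* if $\pi(Yg^{-1})=\pi(Y)$ for all $g\in\Sigma$. Preimages of settled sets are settled.

**Claim.** If $Y$ is not settled, there is $n<k$ such that a product $g$ of $n$ random steps satisfies $\pi(Yg^{-1})\ne\pi(Y)$ with probability at least $k^{-t}$.

Let $U_j\le\mathbb Q^K$ be spanned by the push-forwards $\pi g$, where $g$ is a product of at most $j$ steps. Each $U_j$ is $c$-invariant, and $U_jb\subseteq U_{j+1}$. The chain increases strictly until it stabilises. The functional
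$$\lambda(\mu)=\mu(Y)-\mu(K)\,\pi(Y)/\pi(K)$$
satisfies $\lambda(\pi g)=\pi(Yg^{-1})-\pi(Y)$. Let $n$ be least with $\lambda(U_n)\ne0$. Then $1\le n<k$.

Let $o_j$ be the order of $c$ on $U_j/U_{j-1}$. By induction, the class of $\pi\,bc^{a_1}\cdots bc^{a_n}$ modulo $U_{n-1}$ depends only on the residues $a_j\bmod o_j$. At least one choice of these residues makes $\lambda$ nonzero.

A cycle of prime length $p$ contributes exactly one nontrivial irreducible constituent to $\mathbb Q^K$, and $c$ has order $p$ on it. Hence $\prod_jo_j\le k^t$. This proves the claim.

**Settling the fibres.** Fix $y\in K$, and take successive preimages of $\{y\}$ under independent steps $g_1,g_2,\dots$. By stationarity, their $\pi$-weights form a martingale. Its values are integers in $[0,k^{t+1}]$, so the expected sum of its squared increments is at most $k^{2t+2}$.

By the claim, every block of $k$ steps that starts at an unsettled set contributes at least $k^{-t}$ to this sum in conditional expectation. After $J$ blocks, the set is therefore unsettled with probability at most $k^{3t+2}/J$.

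Take $J=k^{3t+4}$ and $V=g_{kJ}\cdots g_1$. With probability at least $1-1/k$, every fibre of $V$ on every recurrent class is settled. In that event, $gV$ and $V$ have the same image on $K$ for every $g\in\Sigma$, since $\pi$ is positive. So $\operatorname{rank}(V|_K)\le\operatorname{rank}(g|_K)$.

Finally, $k^{t+2}+kJ\le k^{3t+6}$, and further steps preserve minimum rank. ∎

*Proof of Theorem B.* Put
$$\ell=\sqrt{k\log k},\qquad t=\lceil k/\ell\rceil,\qquad m=k\prod_{p\le\ell,\ p\text{ prime}}p^{\lfloor\log_pk\rfloor}.$$
Chebyshev's bound on the number of primes gives $\log m=O(\ell)$.

Given $x,y\in\mathcal T_k$, let $E$ be the image of $x^m$. Since $m\ge k$, the map $c=x^m|_E$ is a permutation. Its cycle lengths are less than $\ell^2$ and have no prime factor at most $\ell$. So its nontrivial cycles have prime length, and there are at most $t$ of them. With $b=(yx^m)|_E$, the word $yx^{m(a+1)}$ acts on $E$ as $bc^a$.

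Choose the exponents $a$ independently and uniformly from $\{0,\dots,k^{4t+7}-1\}$. The order of $c$ is at most $k^t$, so each residue is within $k^{-3t-7}$ of uniform in total variation. By Lemma 14, a product of $k^{3t+6}$ such words has minimum rank in $\Sigma$ with probability at least $1/3$.

Concatenate $k^2$ independent products. The result fails to have minimum rank with probability at most $(2/3)^{k^2}<k^{-2k}$. Hence one word $Z$ has minimum rank in the corresponding $\Sigma$ for all $k^{2k}$ pairs $x,y$. It begins with $y$, and
$$|Z|\le m\,k^{O(t)}=\exp\big(O(\sqrt{k\log k})\big).$$

Let $I=EZ$. For $g\in\Sigma$, the map $gZ$ sends $I$ into $I$. It permutes $I$, because $ZgZ$ has the same rank as $Z$. In particular, the words
$$f=yx^mZ,\qquad h=yx^{2m}Z$$
permute $I$. The words $fh$ and $hf$ are distinct and have equal length.

Let $u=v$ be the law from Theorem A. Since $x^mZ$ maps every state into $I$, the equation
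$$x^mZ\;u(fh,hf)=x^mZ\;v(fh,hf)$$
holds in $\mathcal T_k$. Its two sides are distinct words of equal length $\exp(O(\sqrt{k\log k}))$. ∎
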